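\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}[1]{\mathbb{L}^2(#1)}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\spd}{sp}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}

\title{On bounded curvature in Lorentzian length spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
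\maketitle

\begin{abstract}
We prove a Lorentzian counterpart of the theorem of Berestovskii and Nikolaev. A locally compact, strongly causal and regular Lorentzian length space with locally extendible geodesics is a spacetime with a $W^{2,p}$-metric and locally bounded Riemann tensor if and only if, near each point, two-sided triangle comparison holds along the geodesics in some cone of directions. The cone may be arbitrarily narrow, and extendibility may be replaced by the assumption that the space is a topological manifold. Unlike the usual timelike curvature bounds, this condition holds in every smooth strongly causal spacetime. We deduce that on such spaces a two-sided measure contraction condition is equivalent to the vacuum Einstein equations.
\end{abstract}

\tableofcontents

\section{Introduction}

One of the strongest justifications for describing curvature by triangles is a theorem of Berestovskii and Nikolaev \cite{Nik83,BN93}. It says that a locally compact length space with extendible geodesics and curvature locally bounded from both sides is a Riemannian manifold, with a metric of class $W^{2,p}$ for all $p<\infty$. Thus the differentiable structure, the metric tensor and its curvature all arise from inequalities between distances. Since the introduction of Lorentzian length spaces in \cite{KS18}, and already in Busemann's theory of timelike spaces \cite{Bus67}, it has been natural to ask whether the spacetimes of General Relativity can be singled out in the same way.

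Timelike curvature bounds are by now well understood. Building on \cite{Har82,AB08}, they were defined in \cite{KS18}, their various formulations were shown to be equivalent in \cite{BKR24}, and they agree with the smooth notion by \cite{BKOR25}. However, they cannot answer this question. They involve all timelike planes at once, and these form a non-compact set. In dimension at least three, a smooth spacetime whose timelike sectional curvature is bounded from both sides has constant curvature \cite{DN80,Har82}. Even a one-sided bound gives the null sectional curvatures a sign, so in a vacuum spacetime it forces them to vanish and the metric to be flat. In particular, no open subset of the Schwarzschild spacetime has a timelike curvature bound in the usual sense.

We therefore localize the comparison in direction as well as in position. We keep the one-sided triangle comparison of \cite{BKR24}, but impose it only along geodesics of bounded speed relative to a reference point. In physical terms, we bound the tidal forces on an open set of freely falling observers. Our main result, Theorem \ref{thm:main}, says that for spaces without boundary this condition characterizes the spacetimes with $W^{2,p}$-metric and locally bounded Riemann tensor. No dimension bound or differentiable structure is assumed, and the range of speeds may be as small as one likes. All smooth strongly causal spacetimes belong to this class.

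We give two applications. Synthetic versions of the energy conditions and of the Einstein equations were proposed in \cite{McC20,MS23,CM24}, which raises the question whether synthetic solutions are classical ones. Theorem \ref{thm:einstein} answers it affirmatively for spaces of bounded curvature and a vacuum condition of measure contraction type. Corollary \ref{cor:inext} shows that curvature singularities, such as that of Schwarzschild, cannot be removed by a synthetic extension of bounded curvature without boundary.

The closest earlier results in Lorentzian signature are the study of tangent cones under upper curvature bounds in \cite{BR26} and the inextendibility theorems of \cite{GKS19,BHS26}. They use the unrestricted bounds and do not produce a manifold. We start from the description of curvature bounds by convexity in \cite{BKR24}. From the Riemannian theory we borrow distance coordinates \cite{BN93} and the homological proof of geodesic extendibility \cite[Section II.5]{BH99}. The Riemannian arguments depend on joining any two nearby points by a geodesic, which is impossible here. We use light signals and polarization instead, and we bound the curvature by constructing almost parallel frames at all scales. The final gain of one derivative is a theorem of Reintjes and Temple \cite{RT22}, of which we include a short proof in the case we need. The converse direction uses regularization in the manner of \cite{CG12,KSS14,CL08}.

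\section{Preliminaries}

For the basic theory of Lorentzian length spaces we refer to \cite{KS18}.

\begin{rem}[Notations and conventions]\label{rem:conv}
Throughout, $(X,d,\ll,\leq,\tau)$ is a locally compact, strongly causal and regular Lorentzian length space. Regularity means that distance realizers between timelike related points contain no null segment.
\begin{enumerate}
\item A \emph{geodesic} is a continuous curve $\gamma$ with $\tau(\gamma(s),\gamma(t))=t-s$ for $s\leq t$, that is, a timelike distance realizer parametrized by $\tau$-arclength. A \emph{segment} is a geodesic defined on a compact interval.
\item A \emph{geodesic neighbourhood} is a causally convex open set $U$ such that $\tau$ is finite and continuous on $U\times U$, the relation $\leq$ is closed in $U\times U$, and any $x\ll y$ in $U$ are joined by a segment. By strong causality and \cite[Lemma 4.3]{GKS19}, these sets form a basis of the topology. For $o,x,y\in U$ we have
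\begin{equation}\label{eq:strict}
o\ll x\leq y,\quad x\neq y\quad\Longrightarrow\quad \tau(o,x)<\tau(o,y).
\end{equation}
Otherwise a segment from $o$ to $x$, followed by a causal curve from $x$ to $y$, would violate regularity.
\item We write $h_p=\tau(p,\cdot)^2$ and $h^p=\tau(\cdot,p)^2$.
\item Lorentzian metrics have signature $(-,+,\dots,+)$. In a chart, $|\cdot|$ is the Euclidean norm and $B(x,r)$ a Euclidean ball. The letter $C$ and the symbol $O(\cdot)$ stand for constants that are uniform near the point under consideration.
\end{enumerate}
\end{rem}

\begin{defi}[Extendibility]
$X$ has \emph{locally extendible geodesics} if each point has a neighbourhood in which every segment can be prolonged, as a geodesic, beyond both endpoints.
\end{defi}

\begin{defi}[Spacetimes of bounded curvature]\label{def:spacetime}
A \emph{spacetime of bounded curvature} is a manifold without boundary with a time-oriented Lorentzian metric $g$ and an atlas such that, for all $p<\infty$, the transition maps are in $W^{3,p}_{\loc}$, the components of $g$ are in $W^{2,p}_{\loc}$, and the components of the Riemann tensor are in $L^\infty_{\loc}$. We say that $X$ \emph{is} such a spacetime if it carries such a structure inducing its topology, its causal relation and its time separation.
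\end{defi}

Such a metric is $C^{1,\alpha}$ for all $\alpha<1$, and every $C^{1,1}$-metric is an example. A strongly causal spacetime of bounded curvature satisfies the assumptions of Remark \ref{rem:conv}, by \cite[Theorem 5.12]{KS18} together with \cite{CG12,GL18}.

Let $\lm{k}$ be the model plane of curvature $k$. Its finite diameter $D_k$ is $\pi/\sqrt{-k}$ for $k<0$ and $\infty$ otherwise. The modified distance function is $\md^k(t)=M_k(t^2)$, where
\[
M_k(h)=\sum_{j\geq1}\frac{k^{j-1}h^j}{(2j)!}.
\]
We use two facts from \cite[Proposition 4.20, Theorem 4.24, Lemma 4.27]{BKR24}.
\begin{enumerate}
\item[(F1)] Let $\bar\gamma$ be a unit speed side of a comparison triangle in $\lm{k}$, with opposite vertex $\bar p$. There is a solution of $f''-kf=1$ which equals $\md^k$ of the time separation between $\bar p$ and $\bar\gamma(t)$ where these are causally related, and which is negative elsewhere.
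\item[(F2)] A continuous function satisfies $f''-kf\geq1$ in the sense of distributions if and only if, on each interval of length less than $D_k$, it lies below the solution of $f''-kf=1$ with the same boundary values. It is then locally semiconvex. The analogous statement holds for the reverse inequality.
\end{enumerate}
Since $2M_k'+4hM_k''-kM_k=1$, for every $C^{1,1}$-function $h(t)$ the function $f=M_k\circ h$ satisfies almost everywhere
\begin{equation}\label{eq:identity}
f''-kf-1=M_k'(h)\,(h''-2)+4M_k''(h)\,D,\qquad D:=\tfrac14(h')^2-h.
\end{equation}
In Minkowski space, with $h=h_p\circ\gamma$, the quantity $D$ is the squared spatial distance from $p$ to the line $\gamma$.

\section{Curvature comparison along observers}

\begin{defi}[Comparison along a geodesic]\label{def:comp}
Let $K>0$ and let $U$ be a geodesic neighbourhood with $\sup_{U\times U}\tau<\pi/\sqrt K$. A geodesic $\gamma$ in $U$ satisfies \emph{$K$-comparison in $U$} if the following holds. Consider a timelike triangle in $U$ with one side contained in $\gamma$, a point $m$ on that side, and the opposite vertex $p$. Then
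\[
\tau_{-K}(\bar p,\bar m)\leq\tau(p,m)\leq\tau_K(\bar p,\bar m),\qquad
\tau_{-K}(\bar m,\bar p)\leq\tau(m,p)\leq\tau_K(\bar m,\bar p),
\]
where $\tau_{\pm K}$ is evaluated in a comparison triangle in $\lm{\pm K}$.
\end{defi}

Imposing this for all $\gamma$ would give the usual lower bound $K$ and upper bound $-K$, see \cite[Definition 3.2]{BKR24}.

\begin{defi}[Bounded curvature]\label{def:bounded}
The \emph{boost} relative to $o$ of a segment from $x$ to $y$ in $I^+(o)$ is
\[
\frac{\tau(o,y)-\tau(o,x)}{\tau(x,y)}\geq1.
\]
$X$ has \emph{bounded curvature} if for each $x_0\in X$ there are $K$ and $U$ as in Definition \ref{def:comp}, a point $o\in U$, a neighbourhood $V\subseteq U\cap I^+(o)$ of $x_0$ and a number $b>1$, such that every segment in $V$ of boost less than $b$ satisfies $K$-comparison in $U$.
\end{defi}

In a smooth spacetime, the boost of a short segment is approximately its Lorentz factor relative to the geodesics issuing from $o$.

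\begin{lem}[The differential inequality]\label{lem:ode}
Let $\gamma$ satisfy $K$-comparison in $U$, let $p\in U$, and let $h=h_p\circ\gamma$ or $h=h^p\circ\gamma$. On the interval where $h>0$, the function $h$ is $C^{1,1}$ and $D\geq0$. For $s,t$ in this interval,
\begin{gather}
|h''-2|\leq CD\ \text{ a.e.},\qquad D(t)\leq CD(s),\label{eq:ode}\\
|h(t)-h(s)-h'(s)(t-s)-(t-s)^2|\leq CD(s)(t-s)^2,\label{eq:taylor}\\
D(s)\leq C\,\frac{h(t)^2}{(t-s)^2}\quad\text{if }h(t)>h(s).\label{eq:Dbound}
\end{gather}
Here $C$ depends only on $K$ and $\sup_{U\times U}\tau$.
\end{lem}
\begin{proof}
By (F1) and (F2), $f=M_K\circ h$ satisfies $f''-Kf\geq1$, and $f=M_{-K}\circ h$ satisfies $f''+Kf\leq1$. On $[0,\sup\tau^2]$ the derivatives $M'_{\pm K}$ are bounded below by a positive constant. Hence $h$ is locally both semiconvex and semiconcave, and so locally $C^{1,1}$. The reverse triangle inequality gives $|(\sqrt h)'|\geq1$, that is, $D\geq0$. Now \eqref{eq:identity} yields $|h''-2|\leq CD$.

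It follows that $|D'|=\frac12|h'(h''-2)|\leq C|h'|D$. Since $h$ is monotone and bounded, Gronwall's lemma gives $D(t)\leq CD(s)$. Integrating twice proves \eqref{eq:taylor}. Finally, integrating $|h'|\geq2\sqrt D\geq C^{-1}\sqrt{D(s)}$ from $s$ to $t$ proves \eqref{eq:Dbound}.
\end{proof}

\textbf{Standing assumptions.} Until the end of Section \ref{sec:construction}, $X$ has bounded curvature, and either has locally extendible geodesics or is a topological manifold without boundary. Fix $x_0$ and the data of Definition \ref{def:bounded}, and put $u=\tau(o,\cdot)$.

Shrink $V$ so that it is open and causally convex, with compact closure in $U\cap I^+(o)$. If geodesics are locally extendible, we also arrange that segments in $V$ can be prolonged. By \eqref{eq:strict} and compactness, there is a nondecreasing function $\omega$ with $\omega(t)\to0$ as $t\to0$ and
\begin{equation}\label{eq:modulus}
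d(x,y)\leq\omega(u(y)-u(x))\qquad\text{for }x\leq y\text{ in }\overline V.
\end{equation}
In particular, $\leq$ is antisymmetric on $\overline V$. For $p=o$ we have $D=(u\circ\gamma)^2((u\circ\gamma)'^2-1)$. So there is $\kappa\geq1$ such that, along each segment in $V$ of boost less than $b$,
\begin{equation}\label{eq:speed}
(u\circ\gamma)'(t)^2-1\leq\kappa\big((u\circ\gamma)'(s)^2-1\big)\qquad\text{for all }s,t.
\end{equation}

\begin{lem}[Prolongation]\label{lem:prolong}
Every segment in $V$ of boost less than $b$ can be prolonged beyond both endpoints.
\end{lem}
\begin{proof}
Only the case of a topological manifold needs proof. Let $\gamma$ run from $p$ to $z$. For $z'$ in a neighbourhood $N$ of $z$, segments from $p$ to $z'$ exist, lie in $V$ and have boost less than $b$. Let $\alpha,\beta$ be two of them, with $\alpha(0)=\beta(0)=p$. The triangle $p,\alpha(s),z'$ with long side $\beta$ has a degenerate comparison triangle, so $\tau(\alpha(s),\beta(t))\geq t-s$ for $t>s$. Hence $\alpha(s)\leq\beta(s)$, and by symmetry $\alpha=\beta$.

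These segments are equicontinuous by \eqref{eq:modulus} and \eqref{eq:speed}. Being unique, they depend continuously on $z'$. For $\lambda\in[\frac12,1]$, let $F(z',\lambda)$ be the point at the fraction $\lambda$ of the segment from $p$ to $z'$. If $\gamma$ cannot be prolonged beyond $z$, then $F(z',\lambda)=z$ only for $(z',\lambda)=(z,1)$. Thus $F$ is a homotopy of maps of pairs from the inclusion $(N,N\setminus\{z\})\to(X,X\setminus\{z\})$ to a map with values in $X\setminus\{z\}$. By excision $H_*(X,X\setminus\{z\})=0$, which is false in a manifold. The other endpoint is treated in the same way.
\end{proof}

Fix $1<b_1<b_2<b$ with $\kappa(b_1^2-1)\leq b_2^2-1$. Choose $\ell>0$ and a causally convex open neighbourhood $W$ of $x_0$ such that $u$ varies by at most $\ell$ on $W$, and all points within distance $\omega(b\ell)$ of $\overline W$ lie in $V$.

\begin{defi}[Observers]
A segment is \emph{slow} if it lies in $W$ and has boost less than $b_1$. An \emph{observer at} $x\in\overline W$ is a geodesic $\gamma:[-\ell,\ell]\to V$ with $\gamma(0)=x$ such that $u\circ\gamma$ is $b_2$-Lipschitz. Its \emph{speed} is $\spd(\gamma)=(u\circ\gamma)'(0)$.
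\end{defi}

Observers satisfy $K$-comparison in $U$.

\begin{lem}[Basic properties of observers]\label{lem:obs}
\leavevmode
\begin{enumerate}
\item If $x$ lies on a slow segment, then this segment is part of an observer at $x$.
\item The set of all observers is compact in the uniform topology.
\item For $p\in U$ and any observer $\gamma$, the first two derivatives of $h_p\circ\gamma$ are bounded by $C$ on the part of $[-\ell/2,\ell/2]$ where this function is positive. Moreover, $(h_p\circ\gamma)'(0)$ is continuous in $(p,\gamma)$ where $p\ll\gamma(0)$. The same holds for $h^p$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Parametrize the segment with $x$ at time $0$. Among its extensions to geodesics $\sigma:I\to V$ with $I\subseteq[-\ell,\ell]$ and $u\circ\sigma$ being $b_2$-Lipschitz, choose a maximal one. By \eqref{eq:modulus}, $I$ is closed. If $I\neq[-\ell,\ell]$, Lemma \ref{lem:prolong} gives a further short extension, which has boost less than $b$. We have $(u\circ\sigma)'<b_1$ somewhere on the original segment, so $(u\circ\sigma)'\leq b_2$ on the extension by \eqref{eq:speed}. This contradicts maximality.

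(ii) This follows from \eqref{eq:modulus}, the Arzel\`a--Ascoli theorem and continuity of $\tau$.

(iii) By \eqref{eq:Dbound} with $|t-s|=\ell/2$, the function $D$ is bounded, and hence so are $h'$ and $h''$. Therefore $h'(0)$ is a uniform limit of difference quotients, which are continuous in $(p,\gamma)$.
\end{proof}

\section{Construction of the spacetime}\label{sec:construction}

\subsection{Tangent spaces}

\begin{lem}[First variation]\label{lem:pairing}
For observers $\alpha,\beta$ at the same point there is a number $c(\alpha,\beta)\geq1$ such that, for all $s\in(0,\ell]$,
\begin{equation}\label{eq:pairing}
(h_{\alpha(-s)}\circ\beta)'(0)=2s\,c(\alpha,\beta),\qquad (h^{\beta(s)}\circ\alpha)'(0)=-2s\,c(\alpha,\beta).
\end{equation}
The function $c$ is continuous, and $c(\alpha,\alpha)=1$. If $c(\alpha,\beta)=c(\beta,\alpha)=1$, then $\alpha=\beta$.
\end{lem}
\begin{proof}
Write the two derivatives as $2sA(s)$ and $-2sB(s)$. Then $A,B\geq1$. Put $H(s,t)=\tau(\alpha(-s),\beta(t))^2$ for $s,t\in(0,\ell]$. Since $\tau$ is at most the increment of $u$, we have $H(s,s)\leq4b^2s^2$. By \eqref{eq:Dbound}, $A$ and $B$ are therefore bounded. Applying \eqref{eq:taylor} in each variable gives
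\[
H(s,t)=s^2+t^2+2stA(s)+O(s^2t^2)=s^2+t^2+2stB(t)+O(s^2t^2).
\]
So $|A(s)-B(t)|\leq Cst$. Letting either variable tend to zero shows that $A$ and $B$ are the same constant. Continuity follows from Lemma \ref{lem:obs}(iii).

Suppose $c(\alpha,\beta)=1$ and $t>0$. Then $D=0$ for $h^{\beta(t)}\circ\alpha$, so $\tau(\alpha(s),\beta(t))=t-s$ for $0\leq s<t$ by \eqref{eq:taylor}. Hence $\alpha(t)\leq\beta(t)$. The function $h_{\alpha(-t)}\circ\beta$ shows in the same way that $\alpha(-t)\leq\beta(-t)$. If also $c(\beta,\alpha)=1$, the opposite relations hold too, so $\alpha=\beta$.
\end{proof}

Let $x\in W$, and let $\mathcal F_x$ be the set of those functions $h_p,h^p$ with $p\in U$ that are positive at $x$. An observer $\gamma$ at $x$ defines an element $\dot\gamma\in\R^{\mathcal F_x}$ by $\dot\gamma(f)=(f\circ\gamma)'(0)$. Put
\[
C_x=\{\lambda\dot\gamma:\lambda>0,\ \spd(\gamma)<b_1\},\qquad T_x=\operatorname{span}C_x.
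\]
The final part of a segment from $o$ to $x$ is slow, so there is an observer $\rho_x$ at $x$ of speed one. By \eqref{eq:speed}, $(u\circ\rho_x)'\equiv1$. We write $e_x=\dot\rho_x$. Near $x$ we have $u\geq u(\rho_x(-\ell))+\tau(\rho_x(-\ell),\cdot)$, with equality at $x$. Differentiating along an observer $\beta$ at $x$ gives
\begin{equation}\label{eq:speedpairing}
\spd(\beta)=c(\rho_x,\beta).
\end{equation}

\begin{pop}[The tangent space is Minkowskian]\label{pop:tangent}
The space $T_x$ is finite-dimensional and $C_x$ is an open convex cone in it. There is a Lorentzian scalar product $g_x$ on $T_x$ with $g_x(\dot\alpha,\dot\beta)=-c(\alpha,\beta)$ for all observers $\alpha,\beta$ at $x$ of speed less than $b_1$. Such an observer $\alpha$ is determined by $\dot\alpha$.
\end{pop}
\begin{proof}
\emph{Addition.} Let $\alpha,\beta$ be observers at $x$ of speed less than $b_1$, let $s\in\R$ and $t>0$, and put $y_\theta=\alpha(-\theta s)$, $z_\theta=\beta(\theta t)$. Suppose that, as $\theta\searrow0$, the ratio $\tau(y_\theta,z_\theta)/\theta$ stays away from zero and the boost of the segment from $y_\theta$ to $z_\theta$ has upper limit less than $b_1$. Extend this segment to an observer $\sigma_\theta$ at $y_\theta$. Along a subsequence, $\sigma_\theta\to\sigma$ and $\tau(y_\theta,z_\theta)/\theta\to\lambda>0$. Expanding $f(z_\theta)-f(y_\theta)$ in two ways by Lemma \ref{lem:obs}(iii), for $f\in\mathcal F_x$, we obtain
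\[
\lambda\dot\sigma=s\dot\alpha+t\dot\beta.
\]
Taking $f=h_o$ shows that $\spd(\sigma)$ is the limit of the boosts. Hence $s\dot\alpha+t\dot\beta\in C_x$.

The supposition holds for $s>0$, since then $\tau(y_\theta,z_\theta)\geq\theta(s+t)$. It also holds for $t=1$ and $s=-\eps$ with $\eps>0$ small. Indeed, \eqref{eq:taylor} and \eqref{eq:pairing} give
\[
\tau(y_\theta,z_\theta)^2=\theta^2\big(1-2\eps c(\alpha,\beta)+\eps^2\big)+O(\theta^4).
\]
So $C_x$ is a convex cone, and for $v\in C_x$ and $z\in T_x$ we have $v+\eps z\in C_x$ whenever $|\eps|$ is small.

\emph{The scalar product.} By \eqref{eq:pairing}, $c(\alpha,\beta)$ depends linearly on both $\dot\alpha$ and $\dot\beta$. It therefore extends to a bilinear form $B$ on $T_x$. Since $c\geq1$ and $c(\alpha,\alpha)=1$,
\[
B(v,v)>0,\qquad B(v,w)^2\geq B(v,v)B(w,w)\qquad\text{for }v,w\in C_x.
\]
Insert $w=v+\eps z$. The terms of first order in $\eps$ give $B(v,z)=B(z,v)$, so $B$ is symmetric. By Lemma \ref{lem:pairing}, $\dot\alpha$ now determines $\alpha$. The terms of second order give $B(z,z)\leq0$ whenever $B(v,z)=0$. If equality holds, then $B(v,v)=B(v,w)=B(w,w)$, so $v=w$ by Lemma \ref{lem:pairing}, and $z=0$. Hence $g_x=-B$ is positive definite on $v^\perp$.

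\emph{Finite dimension.} By \eqref{eq:speedpairing}, $C_x$ is contained in the convex cone
\[
\widehat C=\{v\in T_x:\ g_x(v,v)<0,\ \ 0<-g_x(e_x,v)<b_1\sqrt{-g_x(v,v)}\}.
\]
For $v\in\widehat C$, consider the line segment from $e_x$ to $v$. Its intersection with $C_x$ is open in it by the first step, and closed by Lemma \ref{lem:obs}(ii) and (iii). Hence $C_x=\widehat C$.

Equip $T_x$ with the norm given by $\|z\|^2=g_x(z,z)+2g_x(e_x,z)^2$. As $c$ is continuous, so is $\gamma\mapsto\dot\gamma$ with respect to this norm. For $1<b'<b_1$, the set of $\dot\gamma$ with $\spd(\gamma)\leq b'$ is therefore compact. It projects onto a ball in $e_x^\perp$, so $\dim T_x<\infty$.
\end{proof}

In particular, $\rho_x$ is the only observer at $x$ of speed one. By compactness it depends continuously on $x$, and $\rho_{\rho_x(s)}(t)=\rho_x(s+t)$ for small $s,t$.

\subsection{Time separation coordinates}

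Let $n=\dim T_{x_0}$ and $n'=n(n+1)/2$. Since $C_{x_0}$ is open, we can choose observers $\alpha_1,\dots,\alpha_{n'}$ at $x_0$, of speed less than $b_1$, such that $\dot\alpha_1,\dots,\dot\alpha_n$ form a basis of $T_{x_0}$ and the tensors $\dot\alpha_a\otimes\dot\alpha_a$ form a basis of the symmetric $2$-tensors. Fix $s>0$ so small that the segments $\alpha_a|_{[-s,0]}$ are slow, and put
\[
p_a=\alpha_a(-s),\qquad u_a=\tau(p_a,\cdot),\qquad \varphi=(u_1,\dots,u_n).
\]
For $x$ near $x_0$, a segment from $p_a$ to $x$ is slow, so it is part of an observer $\alpha_{a,x}$ at $x$. By \eqref{eq:pairing}, every observer $\beta$ at $x$ satisfies
\begin{equation}\label{eq:du}
(u_a\circ\beta)'(0)=c(\alpha_{a,x},\beta).
\end{equation}
As $x\to x_0$, any limit $\alpha$ of $\alpha_{a,x}$ has $\alpha(-s)=p_a$, so $c(\alpha,\alpha_a)=c(\alpha_a,\alpha)=1$. Thus $\alpha_{a,x}\to\alpha_a$. In particular, $\alpha_{a,x}$ has speed less than $b_1$ for $x$ near $x_0$. The formula $d\varphi(\dot\beta)=(\varphi\circ\beta)'(0)$ defines a linear map $T_x\to\R^n$. At $x_0$ it is an isomorphism by \eqref{eq:du}.

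We measure the separation of two points $y,z$ near $x_0$ by light signals:
\[
r(y,z)=\min\{t\geq0:\ y\leq\rho_z(t)\ \text{ and }\ z\leq\rho_y(t)\}.
\]
This is well defined and tends to zero as $y,z\to x_0$, because $x_0\ll\rho_{x_0}(t)$ for all $t>0$. It vanishes only for $y=z$. Write $r=r(y,z)$. Monotonicity of $u$ and $h_p$ with respect to $\leq$, together with Lemma \ref{lem:obs}(iii), gives
\begin{equation}\label{eq:lip}
|u(y)-u(z)|\leq r,\qquad |h_p(y)-h_p(z)|\leq Cr\quad\text{for all }p\in U.
\end{equation}
For $t\geq r$ we get
\begin{equation}\label{eq:signal}
t-r\leq\tau(y,\rho_z(t))\leq u(\rho_z(t))-u(y)\leq t+r.
\end{equation}
Fix $L>1$ with $(L+1)/(L-1)<b_1$. Then for small $t\geq Lr$, a segment from $y$ to $\rho_z(t)$ is slow.

\begin{pop}[Existence of charts]\label{pop:chart}
The map $\varphi$ is a homeomorphism from a neighbourhood of $x_0$ onto an open subset of $\R^n$. On this neighbourhood,
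\[
C^{-1}r(y,z)\leq|\varphi(y)-\varphi(z)|\leq Cr(y,z).
\]
\end{pop}
\begin{proof}
The upper bound follows from \eqref{eq:lip}. If the lower bound fails, there are $y_k,z_k\to x_0$ with $r_k=r(y_k,z_k)>0$ and $|\varphi(y_k)-\varphi(z_k)|=o(r_k)$. Exchanging the two points if necessary, we may assume $y_k\not\leq\rho_{z_k}(r_k/2)$.

Put $w_k=\rho_{z_k}(Lr_k)$ and $\tau(y_k,w_k)=\lambda_kr_k$. By \eqref{eq:signal}, $|\lambda_k-L|\leq1$, and there is an observer $\sigma_k$ at $w_k$ with $\sigma_k(-\lambda_kr_k)=y_k$. Passing to a subsequence, $\lambda_k\to\lambda$ and $\sigma_k\to\sigma$, where $\spd(\sigma)<b_1$. Expanding $\varphi$ along $\sigma_k$ and $\rho_{w_k}$ gives $d\varphi(\lambda\dot\sigma)=d\varphi(Le_{x_0})$. Hence $\lambda=L$ and $\sigma=\rho_{x_0}$, so that $c(\sigma_k,\rho_{w_k})\to1$.

By \eqref{eq:taylor} and \eqref{eq:pairing}, for $-(L-\frac12)r_k\leq t\leq0$ we have
\[
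\tau(y_k,\rho_{w_k}(t))^2=(Lr_k+t)^2+o(r_k^2)
\]
as long as the left side is positive. For large $k$ the right side is at least $r_k^2/8$. By continuity, the left side is thus positive on the whole interval. So $y_k\ll\rho_{z_k}(r_k/2)$, a contradiction.

Hence $\varphi$ is injective near $x_0$, and it remains to show that it is open. For $y$ near $x_0$, the vectors $d\varphi(\dot\alpha_{a,y})$ with $a\leq n$ form a basis of $\R^n$, by continuity. Let $N$ be a small compact neighbourhood of a point $x$ near $x_0$. By injectivity, for $\xi$ close to $\varphi(x)$ the function $|\varphi-\xi|^2$ attains its minimum over $N$ at an interior point $y$. Its derivatives along the curves $\alpha_{a,y}$ vanish at $y$, so $\varphi(y)=\xi$.
\end{proof}

We now identify a neighbourhood $\Omega$ of $x_0$ with a ball in $\R^n$ by means of $\varphi$, and we shrink $\Omega$ as needed. In this chart, observers are $C^{1,1}$-curves with uniformly bounded velocity and acceleration.

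\begin{pop}[The metric tensor]\label{pop:metric}
For $p\in U$, the function $h_p$ is locally $C^{1,1}$ on $I^+(p)\cap\Omega$, with second derivatives bounded independently of $p$. For $x\in\Omega$, the map $d\varphi:T_x\to\R^n$ is an isomorphism. The resulting Lorentzian metric $g$ on $\Omega$ is Lipschitz.
\end{pop}
\begin{proof}
Let $e=d\varphi(e_{x_0})$. We claim that there is an open cone $\Gamma\ni e$ such that, for small $\Omega$, any $y,z\in\Omega$ with $z-y\in\Gamma$ are joined by a slow segment. Write $z-y=t(e+\xi)$ and put $z'=\rho_z(-t)$. If $|\xi|$ and $\Omega$ are small enough, then $r(y,z')\leq t/L$ by Proposition \ref{pop:chart}. As $z=\rho_{z'}(t)$, the claim follows from \eqref{eq:signal}.

The midpoint $m$ of this segment satisfies $|m-\frac{y+z}2|\leq C|z-y|^2$. For $p\ll y$, Lemma \ref{lem:obs}(iii) gives $|h_p(y)+h_p(z)-2h_p(m)|\leq C|z-y|^2$. By \eqref{eq:lip}, we may replace $m$ by $\frac{y+z}2$ in this inequality. Thus $|\partial_v^2h_p|\leq C|v|^2$ in the sense of distributions for all $v\in\Gamma$. The tensors $v\otimes v$ with $v\in\Gamma$ span the symmetric $2$-tensors, so all second derivatives of $h_p$ are bounded.

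We saw above that $d\varphi$ is surjective. If $d\varphi(v)=0$, the chain rule gives $v(h_p)=0$ for all $p\in U\cap I^-(x)$. By \eqref{eq:pairing}, $v$ is then orthogonal to $C_x$, so $v=0$.

Finally, \eqref{eq:du} says that $-\nabla u_a(x)=\dot\alpha_{a,x}$. Hence $g^{-1}(du_a,du_a)=-1$ for $a=1,\dots,n'$. This is a linear system for $g^{-1}$ with Lipschitz coefficients, and it is invertible near $x_0$ by the choice of the $\alpha_a$. So $g$ is Lipschitz.
\end{proof}

We orient $g$ in time by $e_x$. By \eqref{eq:speedpairing}, $e_x=-\nabla u(x)$.

\subsection{Recovering the time separation}

So far, $g$ is related only to slow segments. The next lemma reaches all causal directions.

\begin{lem}[Expansion of $\tau$]\label{lem:expansion}
For $y,z\in\Omega$ put $Q(y,z)=-g_y(z-y,z-y)$.
\begin{enumerate}
\item If $y\leq z$, then $\tau(y,z)^2=Q(y,z)+O(|z-y|^3)$ and $|z-y|\leq C(u(z)-u(y))$.
\item If $z-y$ is future-directed timelike for $g_y$ and $Q(y,z)>C|z-y|^3$, then $y\ll z$.
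\end{enumerate}
\end{lem}
\begin{proof}
Let $r=r(y,z)>0$, which is comparable to $|z-y|$. On $[0,2Lr]$ consider
\[
h(t)=\tau(y,\rho_z(t))^2,\qquad q(t)=Q(y,\rho_z(t)).
\]
For $t\geq Lr$, a segment from $y$ to $\rho_z(t)$ is slow. At some point it has speed less than $b_1$, and there its velocity is a $g$-unit vector. Its acceleration is bounded and $g$ is Lipschitz, so $h-q=O(r^3)$ on $[Lr,2Lr]$.

On the whole interval, $q''=2+O(r)$. Where $h>0$, we have $D=O(r^2)$ by \eqref{eq:Dbound} and \eqref{eq:signal}, and so $h''=2+O(r^2)$. Consequently, $h-q=O(r^3)$ on the closure of the interval $\{h>0\}$.

If $y\leq z$, this closure contains $0$, which proves the expansion in (i). In particular $Q(y,z)\geq-Cr^3$. Since $-\nabla u$ is a unit timelike vector, this forces $|du_y(z-y)|\geq C^{-1}r$ if $\Omega$ is small. As $u$ is $C^{1,1}$ and $u(z)\geq u(y)$, the second claim in (i) follows.

For (ii), suppose $y\not\ll z$, and let $t_0$ be the last zero of $h$. Then $q(t_0)=O(r^3)$. On the other hand, $\rho_z(t_0)-y=(z-y)+t_0e_z+O(r^2)$, and $z-y$ and $e_z$ are both future-directed timelike for $g_y$. Hence $q(t_0)\geq Q(y,z)-O(r^3)$, and $Q(y,z)=O(r^3)$.
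\end{proof}

\begin{pop}[$X$ is a Lipschitz spacetime]\label{pop:spacetime}
The charts constructed above form a $C^{1,1}$-atlas, and their metrics define a time-oriented, locally Lipschitz Lorentzian metric $g$ on $X$. The causal relation and the time separation of $g$ are $\leq$ and $\tau$.
\end{pop}
\begin{proof}
Let $x$ lie in two charts $\varphi$ and $\tilde\varphi$. Choose $n$ points $q_i\ll x$, close to $x$, on observers for $\varphi$ whose velocities form a basis of $T_x$. By \eqref{eq:pairing}, the functions $h_{q_i}$ have independent differentials at $x$. So they form a chart that is $C^{1,1}$-compatible with $\varphi$. By Proposition \ref{pop:metric}, they are also $C^{1,1}$ with respect to $\tilde\varphi$. Hence $\varphi\circ\tilde\varphi^{-1}$ is locally $C^{1,1}$, and so is its inverse.

By Lemma \ref{lem:expansion}, for a $C^1$-curve $\sigma$ with $\sigma(0)=x$, the limit of $\tau(x,\sigma(t))^2/t^2$ as $t\searrow0$ equals $-g_x(\sigma'(0),\sigma'(0))$ if $\sigma'(0)$ is future-directed timelike, and is zero otherwise. So the metrics and time orientations of different charts agree.

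Let $\sigma$ be a causal curve of $X$ in $\Omega$. By Lemma \ref{lem:expansion}(i), it is Lipschitz when parametrized by $u$, and it is future-directed causal for $g$. Sum the estimate $\tau(y,z)\leq\max(Q(y,z),0)^{1/2}+C|z-y|^{3/2}$ over uniform partitions and let the mesh tend to zero. This gives $L_\tau(\sigma)\leq L_g(\sigma)$. Since $X$ is causally path-connected and $\tau$ is intrinsic, $x\leq y$ implies $x\leq_gy$, and $\tau\leq\tau_g$.

Conversely, let $\sigma:[0,1]\to\Omega$ be future-directed causal for $g$, with $|\sigma'|$ constant. Put $\sigma_\eps(t)=\sigma(t)+\eps\exp(At)\,e$, where $e=d\varphi(e_{x_0})$. As $g$ is Lipschitz, for large $A$ and small $\eps$ we have
\[
g(\sigma_\eps',\sigma_\eps')\leq g(\sigma',\sigma')-\eps\quad\text{a.e.}
\]
The chords of a fine partition of $\sigma_\eps$ therefore satisfy the hypothesis of Lemma \ref{lem:expansion}(ii). By Lemma \ref{lem:expansion}(i) and the reverse triangle inequalities in $X$ and in $(\R^n,g_y)$,
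\[
\tau(\sigma_\eps(0),\sigma_\eps(1))\geq L_g(\sigma_\eps)>L_g(\sigma).
\]
Letting $\eps\to0$ gives $\sigma(0)\leq\sigma(1)$ and $\tau(\sigma(0),\sigma(1))\geq L_g(\sigma)$. For an arbitrary $g$-causal curve, subdivide and use the reverse triangle inequality.
\end{proof}

\subsection{The curvature tensor}

The Christoffel symbols of $g$ are bounded functions. Hence the covariant derivative of a Lipschitz vector field is defined almost everywhere, and it transforms as a tensor under $C^{1,1}$-changes of coordinates.

\begin{lem}[Almost parallel frames]\label{lem:frames}
For all $x$ near $x_0$ and all small $r$ there is a Lipschitz frame $E_1,\dots,E_n$ on $B(x,r)$ whose matrix and inverse matrix are bounded by $C$, and which satisfies $|\nabla E_i|\leq Cr$ almost everywhere.
\end{lem}
\begin{proof}
The Lipschitz vector fields $Y_a=-\nabla u_a$ are unit gradients, so $\nabla_{Y_a}Y_a=0$ almost everywhere. The observer $\alpha_{a,y}$ is an integral curve of $Y_a$ near $y$, since $u_a$ grows along it at unit rate. Let $p\in\Omega$. At almost every $y\in I^+(p)\cap\Omega$ we therefore have
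\[
\Hess h_p(Y_a,Y_a)=Y_a(Y_ah_p)=(h_p\circ\alpha_{a,y})''(0).
\]
Use \eqref{eq:Dbound} with $s=0$ and $t=|y-p|$, and recall that $\tau$ is at most the increment of $u$. This gives $D\leq C|y-p|^2$ along $\alpha_{a,y}$. By \eqref{eq:ode}, the last expression is thus $2+O(|y-p|^2)$. The tensors $Y_a\otimes Y_a$ form a basis, so
\[
\Hess h_p=-2g+O(|y-p|^2).
\]
In other words, $Z_p=-\frac12\nabla h_p$ satisfies $\nabla Z_p=\mathrm{Id}+O(|y-p|^2)$.

Choose affinely independent vectors $v_0,\dots,v_n$ such that the closed balls of radius $2$ around them consist of future-directed timelike vectors for $g_{x_0}$. Put $q_i=x-rv_i$. By Lemma \ref{lem:expansion}, $B(x,2r)\subseteq I^+(q_i)$, and $h_{q_i}-Q(q_i,\cdot)=O(r^3)$ on this ball. This difference has bounded second derivatives. Interpolation on balls of radius $r^{3/2}$ shows that its differential is $O(r^{3/2})$ on $B(x,r)$. So $Z_{q_i}(y)=y-q_i+O(r^{3/2})$ there. The fields
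\[
E_i=\frac{Z_{q_i}-Z_{q_0}}r=v_i-v_0+O(r^{1/2})
\]
have the required properties.
\end{proof}

\begin{pop}[The curvature is bounded]\label{pop:curv}
In every chart of the $C^{1,1}$-structure of $X$, the distributions
\[
R^k_{lab}=\partial_a\Gamma^k_{bl}-\partial_b\Gamma^k_{al}+\Gamma^k_{am}\Gamma^m_{bl}-\Gamma^k_{bm}\Gamma^m_{al}
\]
belong to $L^\infty_{\loc}$.
\end{pop}
\begin{proof}
The conclusion of Lemma \ref{lem:frames} holds locally in every such chart. The distributions $R^k_{lab}$ act on compactly supported Lipschitz functions. Let $\psi$ be such a function and $E$ a Lipschitz vector field. Using $\int(\partial_aE^k\partial_b\psi-\partial_bE^k\partial_a\psi)=0$, we find
\begin{multline*}
\langle R^k_{lab},\psi E^l\rangle=\int\big(\nabla_aE^k\,\partial_b\psi-\nabla_bE^k\,\partial_a\psi\big)\\
+\int\psi\big(\Gamma^k_{am}\nabla_bE^m-\Gamma^k_{bm}\nabla_aE^m\big),
\end{multline*}
with summation over $l$ and $m$. This is bounded by $C\|\nabla E\|_\infty\|\psi\|_{W^{1,1}}$.

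Let $\chi_r$ be a standard mollifier at scale $r$, and write $\chi_r(x-\cdot)\,\partial_l=\sum_i\psi_iE_i$ with the frame of Lemma \ref{lem:frames}. The frame is uniformly Lipschitz, because $\nabla E_i$ and $\Gamma$ are bounded. Hence $\|\psi_i\|_{W^{1,1}}\leq C/r$. It follows that $|R^k_{lab}*\chi_r|(x)\leq C$, uniformly in $x$ and $r$.
\end{proof}

The last step is a case of the optimal regularity theorem of \cite{RT22}.

\begin{pop}[Gain of one derivative]\label{pop:gain}
$X$ is a spacetime of bounded curvature.
\end{pop}
\begin{proof}
In a chart $(x^a)$, on a ball of small radius $r$, solve the elliptic problem
\[
\sum_a\big(\partial_a\partial_ay^k-\Gamma^m_{aa}\partial_my^k\big)=0,\qquad y^k=x^k\ \text{ on the boundary}.
\]
After rescaling to the unit ball, the lower order coefficients are $O(r)$. By the $L^p$-theory \cite[Chapter 9]{GT01}, there is a solution which is in $W^{2,p}$ for all $p<\infty$ and whose differential is uniformly close to the identity. Thus the $y^k$ are local coordinates.

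For $y=y^k$, the tensor $H_{ab}=\partial_a\partial_by-\Gamma^m_{ab}\partial_my$ is in $L^p$, is symmetric, and has $\sum_aH_{aa}=0$. By Proposition \ref{pop:curv},
\begin{multline*}
\partial_cH_{ab}-\partial_aH_{cb}=-(\partial_c\Gamma^m_{ab}-\partial_a\Gamma^m_{cb})\partial_my\\
-\Gamma^m_{ab}\partial_c\partial_my+\Gamma^m_{cb}\partial_a\partial_my\ \in L^p.
\end{multline*}
Setting $c=b$ and summing shows that the divergence of $H$ is in $L^p$ as well. Hence the Euclidean Laplacian of $H_{ab}$ is in $W^{-1,p}$, and $H\in W^{1,p}_{\loc}$ for all $p<\infty$. In particular, $H$ is locally bounded, so the $y^k$ are locally $C^{1,1}$.

The inverse metric in the new coordinates is $\tilde g^{kl}=g^{ab}\partial_ay^k\partial_by^l$. It satisfies
\[
\partial_c\tilde g^{kl}=g^{ab}\big(H^k_{ca}\partial_by^l+\partial_ay^kH^l_{cb}\big)\in W^{1,p}_{\loc}.
\]
Since the matrix $\partial x/\partial y$ is locally Lipschitz, $\tilde g$ is in $W^{2,p}_{\loc}$ as a function of $y$. Its curvature is locally bounded by Proposition \ref{pop:curv}. Finally, a transition map $F$ between two such charts satisfies
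\begin{equation}\label{eq:transition}
\partial_a\partial_bF^k=\Gamma^m_{ab}\partial_mF^k-(\tilde\Gamma^k_{ij}\circ F)\,\partial_aF^i\partial_bF^j,
\end{equation}
so it belongs to $W^{3,p}_{\loc}$.
\end{proof}

\section{Curvature comparison in spacetimes}\label{sec:converse}

In this section we assume only that $X$ is a spacetime of bounded curvature. Fix a chart around $x_0$ in which $g_{x_0}$ is the Minkowski metric. On a small ball put
\[
g_\eps=g*\chi_\eps-A\eps\,(dx^0)^2,
\]
with $A$ so large that $g_\eps(v,v)\leq g(v,v)$ for all $g$-causal $v$. Then $g_\eps\to g$ in $C^1$ and in $W^{2,p}$. The covariant Riemann tensor is the sum of a linear expression in $\partial^2g$ with constant coefficients and of terms quadratic in $\partial g$. Hence the curvatures of the $g_\eps$ are uniformly bounded.

For $x$ near $x_0$ and $|v|\leq\delta$ with $\delta$ small, let $\sigma^\eps_{x,v}:[-2,2]\to\R^n$ be the solution of the geodesic equation of $g_\eps$ with initial data $(x,v)$. Parallel transport along it is $\mathrm{Id}+O(|v|)$ in the chart, and in a parallel frame the Jacobi equation reads $J''=O(|v|^2)J$. Since the Christoffel symbols are bounded, the position and velocity of $\sigma^\eps_{x,v}$ are Lipschitz in $(x,v)$, uniformly in $\eps$. Moreover, $d\exp^\eps_x=\mathrm{Id}+O(|v|)$.

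After decreasing $\delta$, for $x,y\in N=B(x_0,\delta/8)$ there is thus exactly one $v=v_\eps(x,y)$ with $|v|\leq\delta$ and $\exp_x^\eps v=y$. It is uniformly Lipschitz in $(x,y)$, and so is the final velocity $P_\eps(x,y)$. Put $S_\eps(x,y)=-g_\eps(v,v)$. By the Gauss lemma, $\nabla_yS_\eps=-2P_\eps$.

Along a subsequence, all these objects converge uniformly to limits $\sigma_{x,v}$, $\exp_x$, $v(x,y)$, $P$ and $S$. The curves $\sigma_{x,v}$ and their velocities form a local flow, along which $g(\sigma',\sigma')$ is constant. The maps $\exp_x$ are uniformly bi-Lipschitz, with $\exp_xv=x+v+O(|v|^2)$. The functions $S(x,\cdot)$ are $C^{1,1}$ with gradient $-2P$.

\begin{pop}[Local structure of geodesics]\label{pop:normal}
Let $U\subseteq N$ be a geodesic neighbourhood and $x,y\in U$. Then $x\ll y$ if and only if $v(x,y)$ is future-directed timelike. In this case $\tau(x,y)^2=S(x,y)$, and the only segment from $x$ to $y$ is $\sigma_{x,v(x,y)}|_{[0,1]}$, reparametrized by arclength. In particular, $X$ has locally extendible geodesics.
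\end{pop}
\begin{proof}
If $v(x,y)$ is future-directed timelike, the curve $\sigma_{x,v(x,y)}$ shows that $\tau(x,y)^2\geq S(x,y)$. Conversely, a $g$-causal curve from $x$ to $y$ lies in $U$, is $g_\eps$-causal, and is at least as long for $g_\eps$ as for $g$. It lies in a normal neighbourhood of $x$ for $g_\eps$. So $v_\eps(x,y)$ is future-directed causal and the length of the curve is at most $S_\eps(x,y)^{1/2}$, cf.\ \cite[Chapter 5]{ON83}. Letting $\eps\to0$ proves the first two claims.

On $I^+(x)\cap U$, the field $Y=-\nabla\tau(x,\cdot)$ is locally Lipschitz and of unit length, and the radial curves $\sigma_{x,v}$ are tangent to it. Let $z$ be an interior point of a segment from $x$ to $y$. Along $\sigma_{z,v(z,y)}$, the function $\tau(x,\cdot)$ grows exactly by the length of the curve. By the reverse Cauchy--Schwarz inequality, this curve is tangent to $Y$. Integral curves of $Y$ are unique, so $z$ lies on $\sigma_{x,v(x,y)}$. Finally, a short prolongation of $\sigma_{x,v(x,y)}$ at both ends is again a curve of this kind, hence maximizing.
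\end{proof}

\begin{pop}[Comparison at bounded boost]\label{pop:converse}
For every $x_0$ and every $b>1$, there are $K,U,o,V$ as in Definition \ref{def:bounded}.
\end{pop}
\begin{proof}
We will choose $o$ on a fixed geodesic through $x_0$. Then $\nabla\tau(o,\cdot)$ at $x_0$ does not depend on $o$. If $V$ is small, depending on $o$, a segment $\gamma$ in $V$ of boost less than $b$ has $|\gamma'|\leq B$ at some point, by the mean value theorem, with $B$ depending only on $b$. Hence $|\gamma'|\leq2B$ along all of $\gamma$. We claim that for $p\in N$ the function $h(t)=S(p,\gamma(t))$ satisfies
\begin{equation}\label{eq:odeconverse}
|h''-2|\leq\Lambda D,\qquad D\geq0,
\end{equation}
where $\Lambda>0$ depends only on $B$ and the chart.

It suffices to prove this for $g_\eps$ and its unit speed geodesics, since the corresponding functions $h$ converge in $C^1$. We drop the index $\eps$. Let $w=\gamma'(t)$, let $\sigma:[0,1]\to\R^n$ be the geodesic from $p$ to $\gamma(t)$, and let $P=\sigma'(1)$. Let $J$ be the Jacobi field along $\sigma$ with $J(0)=0$ and $J(1)=w$. Then
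\[
h'=-2g(P,w),\qquad h''-2=-2g(J'(1)-w,w).
\]
Write $w=\lambda P+w_0$ with $w_0$ orthogonal to $P$ in the Euclidean sense, and let $J_0$ be the Jacobi field with $J_0(0)=0$ and $J_0(1)=w_0$. Then $J'(1)-w=J_0'(1)-w_0$. This vector is $g$-orthogonal to $P$, because $g(J_0,\sigma')$ is linear. By the Jacobi equation, it is $O(|P|^2|w_0|)$. Therefore
\[
|h''-2|\leq C|P|^2|w_0|^2=C|w\wedge P|^2\leq C|w|^2|P^\perp|^2,
\]
where $P^\perp=P+g(P,w)w$. As $|w|$ is bounded, $|P^\perp|^2$ is at most a constant times $g(P^\perp,P^\perp)=D$. This proves \eqref{eq:odeconverse}.

Put $K=3\Lambda$, so that $4M''_{\pm K}(0)/M'_{\pm K}(0)=\pm2\Lambda$. Now choose $U$ so small that the size bound holds, and that $M'_{\pm K}>0$ and $\pm4M''_{\pm K}/M'_{\pm K}\geq\Lambda$ on the range of $S|_{U\times U}$. Then choose $o$ and $V$. By \eqref{eq:identity}, for $p\in U$ the function $f=M_K\circ h$ satisfies $f''-Kf\geq1$ on the whole domain of $\gamma$. Likewise, $f=M_{-K}\circ h$ satisfies $f''+Kf\leq1$.

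By (F1) and (F2), on the side of a triangle these functions lie below, respectively above, the corresponding model functions. Taking positive parts gives the inequalities of Definition \ref{def:comp}, provided the time orientations match. This is clear for a short side. For the long side, the positivity set of each of the functions consists of two separated intervals, one at each end, corresponding to $m\ll p$ and to $p\ll m$. An inequality between two such functions gives inclusions between the corresponding intervals, so the orientations match here too.
\end{proof}

\section{Equivalence of synthetic and analytic curvature bounds}

We can now assemble our main result.

\begin{thm}[Synthetic characterization of spacetimes of bounded curvature]\label{thm:main}
Let $X$ be a locally compact, strongly causal and regular Lorentzian length space. The following are equivalent:
\begin{enumerate}
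\item $X$ has bounded curvature and locally extendible geodesics.
\item $X$ has bounded curvature and is a topological manifold without boundary.
\item $X$ is a spacetime whose metric is in $W^{2,p}_{\loc}$ for all $p<\infty$ and whose Riemann tensor is locally bounded, in the sense of Definition \ref{def:spacetime}.
\end{enumerate}
In this case the number $b$ in Definition \ref{def:bounded} can be taken arbitrarily large. The spacetime structure is unique: every homeomorphism between open subsets of two such spaces that preserves $\tau$ near the diagonal is a $C^2$-isometry.
\end{thm}
\begin{proof}
Each of (i) and (ii) implies (iii) by Propositions \ref{pop:spacetime} and \ref{pop:gain}. By Propositions \ref{pop:normal} and \ref{pop:converse}, (iii) implies (i) and (ii), for every $b$.

For uniqueness, Proposition \ref{pop:normal} shows that near any point $x$, the functions $h_p$ with $p\ll x$ close to $x$ are $C^{1,1}$, and that suitable ones form a chart. So a homeomorphism as in the statement is locally $C^{1,1}$, and so is its inverse. It is an isometry because $\tau^2$ determines $g$ on timelike vectors. It is $C^2$ by \eqref{eq:transition}.
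\end{proof}

\begin{rem}[On the hypotheses]
A closed half-space of Minkowski space with timelike boundary shows that boundary points must be excluded. The Lorentzian product of $\R$ with a Euclidean cone shows that a one-sided bound does not suffice. An open set of directions is needed as well: in the product of $\R$ with any geodesic metric space, the vertical lines satisfy flat comparison exactly.
\end{rem}

\section{Implications of bounded curvature}

\subsection{The vacuum Einstein equations}

By Theorem \ref{thm:main}, the Ricci tensor of a space satisfying its conditions is a locally bounded tensor determined by $\tau$. Its vanishing can be expressed without derivatives, by a two-sided infinitesimal version of the timelike measure contraction property of \cite{CM24}. For $A\subseteq I^+(p)$, let $A_p$ denote the set of midpoints of segments from $p$ to points of $A$.

\begin{defi}[Synthetic vacuum condition]\label{def:vacuum}
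Let $\mm$ be a Radon measure on $X$ with full support, and let $\nu>0$. We call $(X,\mm)$ a \emph{vacuum of dimension $\nu$} if for each $x_0$ the data in Definition \ref{def:bounded} can be chosen so that the following holds, with a function $\eta(t)\to0$ as $t\to0$. Let $p\in V$, and let $A\subseteq V\cap I^+(p)$ be a compact set such that the segments from $p$ to $A$ have boost less than $b$ and length at most $t$. Then
\begin{equation}\label{eq:vacuum}
|2^\nu\,\mm(A_p)-\mm(A)|\leq\eta(t)\,t^2\,\mm(A).
\end{equation}
\end{defi}

\begin{thm}[Synthetic vacuum solutions are classical]\label{thm:einstein}
Let $X$ be connected and satisfy the conditions of Theorem \ref{thm:main}, and let $n=\dim X$. Then $(X,\mm)$ is a vacuum of dimension $\nu$ if and only if $\nu=n$, the measure $\mm$ is a constant multiple of $\vol_g$, and $\Ric=0$ almost everywhere.
\end{thm}
\begin{proof}
We work near $x_0$, with the notation of Section \ref{sec:converse}. Let $j_p(v)$ be the density of $\exp_p^*\vol_g$ with respect to the volume of $g_p$. We first show that for every $p$ and almost every $v$,
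\begin{equation}\label{eq:jacobian}
\begin{split}
j_p(v)&=1-I_p(v)+O(|v|^4),\\
I_p(v)&=\int_0^1s(1-s)\Ric\big(\sigma_{p,v}'(s),\sigma_{p,v}'(s)\big)\,ds.
\end{split}
\end{equation}
For $g_\eps$, this follows by integrating the Jacobi equation twice in a parallel frame and taking the determinant. The maps $\exp_p^\eps$ are uniformly bi-Lipschitz and converge uniformly, so the densities $j_p^\eps$ converge weakly to $j_p$. Since also $\Ric_\eps\to\Ric$ in $L^1$, for each $s>0$ the integrands converge in $L^1(dv)$. They are uniformly bounded, and \eqref{eq:jacobian} follows.

The midpoint map sends $\exp_pv$ to $\exp_p(v/2)$, so it multiplies $\vol_g$ by $2^{-n}j_p(v/2)/j_p(v)$. If $\Ric=0$, this factor is $2^{-n}(1+O(|v|^4))$. At bounded boost $|v|\leq Ct$, so \eqref{eq:vacuum} holds with $\eta(t)=Ct^2$.

Conversely, assume \eqref{eq:vacuum}. Let $e=-\nabla\tau(o,\cdot)$ at $x_0$. There is an open cone $\Gamma\ni e$ such that, for $p$ near $x_0$ and small $v\in\Gamma$, the segment from $p$ to $\exp_pv$ has boost less than $b$ and length comparable to $|v|$.

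\emph{The dimension.} Fix a closed ball $\mathcal B\subseteq\Gamma$ around $e$ and a small $t_0>0$. Put $A^k=\exp_p(2^{-k}t_0\mathcal B)$. Iterating \eqref{eq:vacuum} shows that $\mm(A^k)$ is comparable to $2^{-\nu k}\mm(A^0)$. As $\mm$ has full support, it is comparable to $2^{-\nu k}$, uniformly in $p$. For $p=x-2^{-k}t_0e$ and large $k$, the set $A^k$ lies between two balls around $x$ with radii comparable to $2^{-k}$. Hence $\mm(B(x,r))$ is comparable to $r^\nu$, uniformly for $x$ near $x_0$ and small $r$. By a covering argument, $\nu=n$ and $\mm=\exp(\psi)\vol_g$ with $\psi$ bounded near $x_0$.

\emph{The density.} Now \eqref{eq:vacuum} and \eqref{eq:jacobian} give, for every $p$ and almost every small $v\in\Gamma$,
\begin{equation}\label{eq:pointwise}
\psi(\exp_p(v/2))-\psi(\exp_pv)+I_p(v)-I_p(v/2)=o(|v|^2).
\end{equation}
Since $I_p(v)=O(|v|^2)$, iteration yields $|\psi(\exp_p(2^{-k}v))-\psi(\exp_pv)|\leq C|v|^2$ for all $k$. If $p$ is a Lebesgue point of $\psi$, the first term converges to $\psi(p)$ in $L^1(dv)$. So $|\psi(y)-\psi(p)|\leq C|y-p|^2$ for almost all nearby pairs with $y-p$ in a slightly smaller cone. Thus the distributional derivatives of $\psi$ vanish in an open set of directions. Hence $\psi$ is locally constant, and therefore constant.

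\emph{The Ricci tensor.} Let $p$ be a Lebesgue point of $\Ric$. As $r\to0$, the functions $w\mapsto r^{-2}I_p(rw)$ converge to $\frac16\Ric_p(w,w)$ in $L^1_{\loc}$. So \eqref{eq:pointwise} gives $\frac18\Ric_p(w,w)=0$ for all $w\in\Gamma$, and $\Ric_p=0$.
\end{proof}

One cannot conclude that $g$ is $C^2$, as vacuum plane waves with a bounded discontinuous profile show.

\subsection{Curvature singularities}

By an \emph{extension} of a smooth spacetime $M$ we mean a connected Lorentzian length space containing $M$ as a proper open subset, whose time separation agrees with that of $M$ near the diagonal of $M\times M$.

\begin{cor}[Curvature singularities are not removable]\label{cor:inext}
Let $M$ be a smooth, strongly causal spacetime. Suppose that at each incomplete end of each inextendible timelike geodesic, the Riemann tensor is unbounded in a parallel frame. Then $M$ has no extension satisfying (i) or (ii) of Theorem \ref{thm:main}. In particular, this applies to the maximal analytic Schwarzschild spacetime.
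\end{cor}
\begin{proof}
Let $X$ be such an extension. By Theorem \ref{thm:main}, $X$ is a spacetime of bounded curvature and the inclusion of $M$ is a $C^2$-isometry. Take $x\in\partial M$ and $y\ll x$ in a small geodesic neighbourhood $U$ of $x$. If $y\in M$, consider the segment from $y$ to $x$. Otherwise, consider the segment from $y$ to a point of $I^+(y)\cap U\cap M$, which exists because $I^+(y)$ is a neighbourhood of $x$.

In both cases, a timelike geodesic of $M$ reaches $\partial M$ in finite proper time. In a chart of $X$ around its endpoint, the velocity and the Christoffel symbols are bounded, and hence so are parallel frames and their inverses. The Riemann tensor is essentially bounded in this chart and continuous on $M$. It is therefore bounded in a parallel frame along the geodesic, a contradiction. In the Schwarzschild spacetime, the Kretschmann scalar diverges at every incomplete end of a timelike geodesic.
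\end{proof}

\begin{thebibliography}{BKOR25}
\addcontentsline{toc}{section}{References}
\small

\bibitem[AB08]{AB08} S.~B. Alexander and R.~L. Bishop. Lorentz and semi-Riemannian spaces with Alexandrov curvature bounds. \emph{Comm. Anal. Geom.} 16, 2008.

\bibitem[BH99]{BH99} M.~R. Bridson and A. Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[BHS26]{BHS26} T. Beran, J. Harvey and C. S\"amann. Curvature bounds, regularity and inextendibility of spacetimes. arXiv:2603.20802, 2026.

\bibitem[BKOR25]{BKOR25} T. Beran, M. Kunzinger, A. Ohanyan and F. Rott. The equivalence of smooth and synthetic notions of timelike sectional curvature bounds. \emph{Proc. Amer. Math. Soc.} 153, 2025.

\bibitem[BKR24]{BKR24} T. Beran, M. Kunzinger and F. Rott. On curvature bounds in Lorentzian length spaces. \emph{J. Lond. Math. Soc.} 110, 2024.

\bibitem[BN93]{BN93} V.~N. Berestovskij and I.~G. Nikolaev. Multidimensional generalized Riemannian spaces. In \emph{Geometry IV}, Encyclopaedia Math. Sci. 70. Springer, 1993.

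\bibitem[BR26]{BR26} J. Barton and J. R\"ohrig. Space of timelike directions and curvature bounds. arXiv:2603.06458, 2026.

\bibitem[Bus67]{Bus67} H. Busemann. Timelike spaces. \emph{Dissertationes Math.} 53, 1967.

\bibitem[CG12]{CG12} P.~T. Chru\'sciel and J.~D.~E. Grant. On Lorentzian causality with continuous metrics. \emph{Classical Quantum Gravity} 29, 2012.

\bibitem[CL08]{CL08} B.-L. Chen and P.~G. LeFloch. Injectivity radius of Lorentzian manifolds. \emph{Comm. Math. Phys.} 278, 2008.

\bibitem[CM24]{CM24} F. Cavalletti and A. Mondino. Optimal transport in Lorentzian synthetic spaces, synthetic timelike Ricci curvature lower bounds and applications. \emph{Camb. J. Math.} 12, 2024.

\bibitem[DN80]{DN80} M. Dajczer and K. Nomizu. On sectional curvature of indefinite metrics II. \emph{Math. Ann.} 247, 1980.

\bibitem[GKS19]{GKS19} J.~D.~E. Grant, M. Kunzinger and C. S\"amann. Inextendibility of spacetimes and Lorentzian length spaces. \emph{Ann. Global Anal. Geom.} 55, 2019.

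\bibitem[GL18]{GL18} M. Graf and E. Ling. Maximizers in Lipschitz spacetimes are either timelike or null. \emph{Classical Quantum Gravity} 35, 2018.

\bibitem[GT01]{GT01} D. Gilbarg and N.~S. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, 2001.

\bibitem[Har82]{Har82} S.~G. Harris. A triangle comparison theorem for Lorentz manifolds. \emph{Indiana Univ. Math. J.} 31, 1982.

\bibitem[KS18]{KS18} M. Kunzinger and C. S\"amann. Lorentzian length spaces. \emph{Ann. Global Anal. Geom.} 54, 2018.

\bibitem[KSS14]{KSS14} M. Kunzinger, R. Steinbauer and M. Stojkovi\'c. The exponential map of a $C^{1,1}$-metric. \emph{Differential Geom. Appl.} 34, 2014.

\bibitem[McC20]{McC20} R.~J. McCann. Displacement convexity of Boltzmann's entropy characterizes the strong energy condition from general relativity. \emph{Camb. J. Math.} 8, 2020.

\bibitem[MS23]{MS23} A. Mondino and S. Suhr. An optimal transport formulation of the Einstein equations of general relativity. \emph{J. Eur. Math. Soc.} 25, 2023.

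\bibitem[Nik83]{Nik83} I.~G. Nikolaev. Smoothness of the metric of spaces with bilaterally bounded curvature in the sense of A.~D. Aleksandrov. \emph{Sibirsk. Mat. Zh.} 24, 1983.

\bibitem[ON83]{ON83} B. O'Neill. \emph{Semi-Riemannian geometry}. Academic Press, 1983.

\bibitem[RT22]{RT22} M. Reintjes and B. Temple. On the optimal regularity implied by the assumptions of geometry I: connections on tangent bundles. \emph{Methods Appl. Anal.} 29, 2022.

\end{thebibliography}

\end{document}
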